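\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\arccosh}{arccosh}
\newcommand{\R}{\mathbf R}
\newcommand{\Sph}{\mathbf S}
\newcommand{\cL}{\mathcal L}

\title[Minimal surfaces spanning a slab]
{The Plateau--Douglas problem and the boundary length\\ of minimal surfaces spanning a slab}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if closed curves in two parallel planes bound a connected minimal surface, then so do the two coaxial circles with the same total lengths. The genus, the number of curves, and the self-intersections are unrestricted. This gives the sharp length criterion for the Plateau--Douglas problem in a slab, which Bernstein--Breiner had obtained for one simple curve in each plane. The main step is a differential inequality for the mountain-pass levels of height functions between the boundary curves, summed over a maximal spanning tree. That inequality holds for minimal hypersurfaces of every dimension, and yields a sharp criterion in terms of the mean widths of their boundary components.
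\end{abstract}

\maketitle

\section{Introduction}

The Plateau--Douglas problem \cite{douglas} asks which systems of closed curves bound a connected minimal surface. It has no solution when the curves are short and far apart, and one seeks the exact threshold. We determine this threshold for curves in two parallel planes.

By a \emph{minimal hypersurface} we mean a compact $n$-manifold $\Sigma$ with boundary, $n\geq2$, together with a continuous map $X\colon\Sigma\to\R^{n+1}$ which is a minimal immersion in the interior. It need not be embedded or orientable. Its \emph{contours} are the restrictions of $X$ to the components of $\partial\Sigma$. Points of $\R^{n+1}=\R^n\times\R$ are written $(x,z)$.

\begin{theorem}\label{thm:main}
Let $\Sigma$ be a connected minimal surface in $\R^3$ whose contours lie in the planes $z=0$ and $z=d>0$. Suppose that the contours in these planes have total lengths $L_-$ and $L_+$ respectively, where $0<L_\pm<\infty$. Then
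\begin{equation}\label{eq:main}
d\leq\max_{0<2\pi\lambda\leq\min\{L_-,L_+\}}
\lambda\left(\arccosh\frac{L_-}{2\pi\lambda}+\arccosh\frac{L_+}{2\pi\lambda}\right),
\end{equation}
with equality only if $X(\Sigma)$ is a piece of a catenoid bounded by coaxial circles of lengths $L_\pm$. Furthermore,
\begin{equation}\label{eq:total}
L_-+L_+\geq 2\pi\sinh(\alpha)\,d\approx 9.48\,d,
\end{equation}
where $\alpha$ is the positive root of $\alpha\tanh\alpha=1$.
\end{theorem}

Inequality \eqref{eq:main} holds precisely when coaxial circles of lengths $L_\pm$ in the two planes bound a catenoid. So it characterizes the triples $(L_-,L_+,d)$ which occur.

Nonexistence criteria for the Plateau--Douglas problem have been given by Nitsche \cite{nitsche}, Hildebrandt \cite{hildebrandt}, Osserman--Schiffer \cite{osserman-schiffer}, and Dierkes \cite{dierkes}, among others. The sharp comparison of lengths with the catenoid goes back to the convexity theorem of Osserman--Schiffer for level curves of minimal annuli. Bernstein--Breiner \cite{bernstein-breiner} used that theorem to establish the above criterion when each plane contains a single simple closed curve. For arbitrarily many curves, the criterion of White \cite{white} gives \eqref{eq:total} with the constant $\pi$; see Miura \cite{miura} for a discussion and for a criterion involving the diameter.

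The difficulty with several curves is that their total length does not control the size of their convex hull. We obtain Theorem~\ref{thm:main} from the next result, in which each contour is measured separately. The \emph{mean radius} of a compact set $\Gamma\subset\R^{n+1}$ is half the mean width of its horizontal projection:
$$
R(\Gamma)\coloneqq\int_{\Sph^{n-1}}\max_{(x,z)\in\Gamma}\langle x,\theta\rangle\,d\theta,
$$
where $d\theta$ is the uniform probability measure. The \emph{height} of $\Gamma$ is $\max_\Gamma z-\min_\Gamma z$. Let $D_n(R_-,R_+)$ be the largest distance at which coaxial horizontal $(n-1)$-spheres of radii $R_\pm$ bound an $n$-dimensional catenoid; see \eqref{eq:D}.

\begin{theorem}\label{thm:width}
Let $\Sigma$ be a connected minimal hypersurface in $\R^{n+1}$. Suppose that each contour lies in one of the half-spaces $z\leq0$ and $z\geq d>0$, and that both contain a contour. Let $R_-,R_+>0$ be upper bounds for the sums of the mean radii of the contours in these half-spaces respectively. Then
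\begin{equation}\label{eq:width}
d\leq D_n(R_-,R_+)+V,
\end{equation}
where $V$ is the sum of the heights of those contours which are not alone in their half-space.
\end{theorem}

Thus $V=0$ if the contours are horizontal, or if there are only two of them, and then \eqref{eq:width} is sharp for all $R_\pm$. Since the mean radius is at most half the diameter, this also gives the sharp criterion in terms of the sums of the diameters of the contours.

Section~\ref{sec:catenoid} collects the facts we need about catenoids and the linear equation satisfied by their support functions. In Section~\ref{sec:passes} we fix a height function on $\Sigma$ and study the highest level at which one can travel between two given contours. These levels depend on the direction of the height function, and individually they need not satisfy any differential inequality. In Section~\ref{sec:tree} we show that their sum over a maximal spanning tree is nevertheless a subsolution of the catenoid equation (Proposition~\ref{prop:tree}). Section~\ref{sec:proofs} applies this result to a suitable grouping of the contours and completes the proofs.

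For $n=2$, the local computation in Section~\ref{sec:passes} reflects the classical fact that the support function of a minimal surface solves $\Delta u+2u=0$ on the Gauss sphere. A component function on the sphere of directions also appears in the recent proof of Minkowski's inequality for surfaces by Li--Li \cite{li-li}; see also Luo--Wei \cite{luo-wei}, who use a mean width estimate of Topping. We do not use the results of these papers.

\section{Basic Catenoid Data}\label{sec:catenoid}

\subsection{The profile}
Put $m\coloneqq n-1$, and for $s\in\R$ set
$$
w(s)\coloneqq(1+s^2)^{1/(2m)},\qquad
Z(s)\coloneqq\int_0^s\frac{w(\tau)}{m(1+\tau^2)}\,d\tau .
$$
Then $w$ is even, $Z$ is odd, and $w'=sZ'$. A vertical catenoid with neck radius $\lambda$ is generated by a profile $r(z)$ with $r^m/\sqrt{1+r'^2}=\lambda^m$. In terms of the parameter $s=-r'$, this profile is
\begin{equation}\label{eq:profile}
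r=\lambda w(s),\qquad z=\text{const}-\lambda Z(s).
\end{equation}
For $0<\lambda\leq\min\{R_-,R_+\}$ define $s_\pm\geq0$ by $\lambda w(s_\pm)=R_\pm$. Then
\begin{equation}\label{eq:D}
D_n(R_-,R_+)=\max_\lambda\ \lambda\big(Z(s_-)+Z(s_+)\big).
\end{equation}
When $n=2$ we have $Z=\sinh^{-1}$, so the right side of \eqref{eq:main} is $D_2(L_-/2\pi,L_+/2\pi)$.

We say that $s_-,s_+>0$ are \emph{conjugate} if
\begin{equation}\label{eq:conjugate}
Z(s_-)+Z(s_+)=\frac{w(s_-)}{s_-}+\frac{w(s_+)}{s_+}.
\end{equation}
For $n=2$, the pair $s_-=s_+=\sinh\alpha$ is conjugate, since $\alpha=\coth\alpha$.

\begin{lemma}\label{lem:conjugate}
For all $R_\pm>0$ there are conjugate $s_\pm$ such that
$$
D_n(R_-,R_+)=\frac{R_-}{s_-}+\frac{R_+}{s_+},\qquad
\frac{R_-}{w(s_-)}=\frac{R_+}{w(s_+)}.
$$
\end{lemma}

\begin{proof}
The function of $\lambda$ in \eqref{eq:D} is positive. It tends to $0$ as $\lambda\to0$, since $Z$ grows at most logarithmically. By $w'=sZ'$, its derivative is the left side of \eqref{eq:conjugate} minus the right side, which tends to $-\infty$ as $\lambda\to\min\{R_-,R_+\}$. So the maximum is attained at an interior critical point. There \eqref{eq:conjugate} holds, and multiplying it by $\lambda$ gives the result.
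\end{proof}

\subsection{The catenoid equation}
The support function $r+sz$ of the profile \eqref{eq:profile} is annihilated by the operator
$$
\ell\varphi\coloneqq m(1+s^2)\varphi''-s\varphi'+\varphi
=m(1+s^2)w\Big(\frac{\varphi'}{w}\Big)'+\varphi .
$$
Indeed, the solutions of $\ell\varphi=0$ are spanned by $s$ and $w-sZ$.

\begin{lemma}\label{lem:ODE}
Let $\varphi\colon\R\to\R$ be a Lipschitz function with $\ell\varphi\geq0$ in the sense of distributions, and let $s_\pm$ be conjugate. Then
$$
\frac{\varphi(s_-)}{s_-}+\frac{\varphi(-s_+)}{s_+}\geq0,
$$
with equality only if $\ell\varphi=0$ on $(-s_+,s_-)$.
\end{lemma}

\begin{proof}
Let $c\coloneqq Z(s_-)-w(s_-)/s_-$ and $\chi\coloneqq w-s(Z-c)$. Then $\ell\chi=0$ and $\chi'=c-Z$. By \eqref{eq:conjugate},
$$
\chi(s_-)=\chi(-s_+)=0,\qquad
\frac{\chi'}{w}(s_-)=-\frac1{s_-},\qquad
\frac{\chi'}{w}(-s_+)=\frac1{s_+}.
$$
As $\chi$ is strictly concave, it is positive on $(-s_+,s_-)$. Since $\ell\varphi$ is a measure, $\varphi'$ has locally bounded variation, and we may integrate by parts twice:
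$$
0\leq\int_{-s_+}^{s_-}\frac{\chi\,\ell\varphi}{m(1+s^2)w}
=-\Big[\frac{\chi'\varphi}{w}\Big]_{-s_+}^{s_-}
=\frac{\varphi(s_-)}{s_-}+\frac{\varphi(-s_+)}{s_+}.\qedhere
$$
\end{proof}

\subsection{The cylinder of directions}
We represent nonvertical directions by the points $y=(\theta,s)$ of the cylinder $Y\coloneqq\Sph^{n-1}\times\R\subset\R^{n+1}$. On $Y$ consider the elliptic operator
$$
\cL u\coloneqq m^2(1+s^2)u_{ss}+\Delta_\theta u+m(u-su_s),
$$
where $\Delta_\theta$ is the Laplacian of $\Sph^{n-1}$. We apply it to functions on $\R^{n+1}$ by restriction. If $\bar u(s)\coloneqq\int u(\theta,s)\,d\theta$, then
\begin{equation}\label{eq:average}
\overline{\cL u}=m\,\ell\bar u .
\end{equation}

Suppose that $\beta$ is smooth in a neighborhood in $\R^{n+1}$ of a point $y\in Y$, and that at this point
\begin{equation}\label{eq:jet}
\beta=\langle\nabla\beta,y\rangle,\qquad \nabla^2\beta(y,\cdot)=0 .
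\end{equation}
Let $e\coloneqq(-s\theta,1)/\sqrt{1+s^2}$. Then $y^\perp$ is the orthogonal sum of $\R e$ and $T_\theta\Sph^{n-1}$, and \eqref{eq:jet} gives
$$
(1+s^2)\beta_{ss}=\nabla^2\beta(e,e),\qquad
\Delta_\theta\beta+m(\beta-s\beta_s)=\tr_{T_\theta\Sph^{n-1}}\nabla^2\beta .
$$
Hence, at $y$,
\begin{equation}\label{eq:trace}
\cL\beta=\tr_{y^\perp}(Q\,\nabla^2\beta),\qquad
Q\coloneqq I+(m^2-1)\,e\otimes e .
\end{equation}
The only property of $Q$ that we will use is $I\leq Q\leq m^2I$.

\section{Passes Between Contours}\label{sec:passes}

Let $\Sigma$ be a connected minimal hypersurface. Partition $\partial\Sigma$ into $k\geq2$ nonempty sets $B_1,\dots,B_k$, each a union of components, and choose disjoint smooth closed collar neighborhoods $N_i$ of $B_i$. Let $K$ be the closure of $\Sigma\setminus\bigcup_iN_i$. This is a nonempty compact subset of the interior of $\Sigma$.

\subsection{Levels and barriers}
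For $y\in\R^{n+1}$ let $f_y\coloneqq\langle X,y\rangle$, and for $i\neq j$ set
$$
c_{ij}(y)\coloneqq\sup_\gamma\min_\gamma f_y,
$$
where $\gamma$ ranges over the paths in $\Sigma$ from $N_i$ to $N_j$. These functions are positively homogeneous of degree one, and Lipschitz with constant $\max|X|$.

Call $y\in Y$ \emph{exceptional} if it is normal to $\Sigma$ at a point of $K$ where the second fundamental form vanishes. There are only finitely many exceptional points. Indeed, if $\nu$ is a local unit normal, then the entries of $\nu\otimes\nu$ are real analytic functions on the interior of $\Sigma$. They are critical wherever the second fundamental form vanishes, and a real analytic function has finitely many critical values on a compact set \cite{soucek}.

For the rest of this section fix a nonexceptional $y_0\in Y$, and write $f\coloneqq f_{y_0}$. A \emph{barrier} for the pair $ij$ at level $t$ is a smooth function $\beta$ on a neighborhood of $y_0$ in $\R^{n+1}$ such that
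$$
\beta\leq c_{ij},\qquad \beta(y_0)=t,\qquad
\nabla\beta(y_0)\in X(\Sigma),\qquad \cL\beta(y_0)\geq0 .
$$
Let $\sim_t$ be the equivalence relation on $\{1,\dots,k\}$ generated by the pairs $ij$ which either satisfy $c_{ij}(y_0)>t$ or have a barrier at level $t$.

The function $f$ is harmonic in the interior of $\Sigma$, and it is nonconstant because $y_0$ is not exceptional. So it has no interior local maximum. This has two consequences for the set $U\coloneqq\{f>t\}$. First, every point of $K\cap\{f\geq t\}$ lies in the closure of $U$. Second, every component $W$ of $U$ meets $\partial\Sigma$, since the maximum of $f$ on $\overline W$ is attained in $W$. If $W$ meets both $N_i$ and $N_j$, $i\neq j$, then $c_{ij}(y_0)>t$. So the indices of the collars which meet $W$ lie in a single class of $\sim_t$, which we call the \emph{label} of $W$.

\subsection{Crossing a level}

\begin{lemma}\label{lem:local}
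Every $q\in K$ with $f(q)\geq t$ has a neighborhood $O$ such that all components of $U$ which meet $O$ have the same label. If $q\in N_i$, then this label is the class of $i$.
\end{lemma}

\begin{proof}
If $f(q)>t$, take a connected neighborhood in $U$. So assume that $f(q)=t$. There are two cases.

\emph{Case 1: $q$ is a regular point of $f$.}
Choose $O$ so that $O\cap U$ is connected, and let $W$ be the component of $U$ containing it. Suppose that $q\in N_i$ and $W$ meets $N_j$, $j\neq i$. Join $q$ to $N_j$ by a short arc along which $f$ has positive derivative, followed by a path in $W$. For $y$ near $y_0$, the minimum of $f_y$ on this path is attained at $q$. Hence $\beta(y)\coloneqq\langle X(q),y\rangle\leq c_{ij}(y)$. Since $\cL\beta=0$ by \eqref{eq:trace}, this is a barrier, and $i\sim_tj$.

\emph{Case 2: $q$ is a critical point of $f$.}
Then $y_0$ is normal to $\Sigma$ at $q$, and we identify $T_q\Sigma$ with $y_0^\perp$. The Hessian of $f$ at $q$ is traceless, and it is nonzero since $y_0$ is not exceptional. Let $a_0>0,a_1,\dots,a_m$ be its eigenvalues, $e_0,\dots,e_m$ be corresponding orthonormal eigenvectors, and $\xi=(\xi_0,\xi')$ be the associated normal coordinates about $q$.

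Choose $\tau>0$ and then $\delta>0$ so small that $\partial_0^2f>0$ on the closure of
$$
O\coloneqq\{|\xi_0|<\tau,\ |\xi'|<\delta\},
$$
and the two lids $\{\xi_0=\pm\tau,\ |\xi'|\leq\delta\}$ lie in $U$. Let $W_\pm$ be the components of $U$ containing the lids. Since $f$ is convex in $\xi_0$, every point of $O\cap U$ is joined to one of the lids by a segment in $U$. So $W_\pm$ are the only components which meet $O$.

Suppose that $W_+$ meets $N_j$ and $W_-$ meets $N_l$, where $j\neq l$. We construct a barrier for $jl$. For $1\leq p\leq m$ put
$$
\kappa_p\coloneqq
\begin{cases}
-1/a_p,&a_p<0,\\
m^2/a_0,&a_p\geq0,
\end{cases}
\qquad
b_p\coloneqq2\kappa_p+a_p\kappa_p^2>0 .
$$
We claim that
\begin{equation}\label{eq:b}
\sum_{p=1}^mb_p\geq\frac{m^2}{a_0}.
\end{equation}
This is clear if some $a_p\geq0$. Otherwise $b_p=1/|a_p|$ and $\sum_{p\geq1}|a_p|=a_0$, so \eqref{eq:b} follows from the Cauchy--Schwarz inequality.

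For $y=y_0+\eta$ near $y_0$, write $\eta_p\coloneqq\langle\eta,e_p\rangle$, and let $\beta(y)$ be the minimum of $f_y$ on the segment
$$
S_y\coloneqq\{|\xi_0|\leq\tau,\ \xi_p=\kappa_p\eta_p\ \text{for }1\leq p\leq m\}.
$$
Continue $S_y$ along the lids to their centers, and from there along fixed paths in $W_\pm$ to $N_j$ and $N_l$. The added portions lie in a fixed compact subset of $U$, while $\beta(y)\to t$ as $y\to y_0$. So $\beta\leq c_{jl}$ near $y_0$.

Next we compute the derivatives of $\beta$. We have
$$
f_y(\xi)=\langle X(q),y\rangle+\sum_{p=0}^m\Big(\eta_p\xi_p+\frac{a_p}2\xi_p^2\Big)
+O\big(|\xi|^3+|\eta||\xi|^2\big).
$$
By the implicit function theorem, the minimum point on $S_y$ depends smoothly on $y$ and satisfies $\xi_0=-\eta_0/a_0+O(|\eta|^2)$. Therefore $\beta$ is smooth, and
$$
\beta(y)=\langle X(q),y\rangle-\frac{\eta_0^2}{2a_0}+\frac12\sum_{p=1}^mb_p\eta_p^2+O(|\eta|^3).
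$$
Thus $\beta(y_0)=t$, $\nabla\beta(y_0)=X(q)$, and \eqref{eq:jet} holds at $y_0$. By \eqref{eq:trace} and \eqref{eq:b},
$$
\cL\beta(y_0)=-\frac{\langle Qe_0,e_0\rangle}{a_0}+\sum_{p=1}^mb_p\langle Qe_p,e_p\rangle
\geq-\frac{m^2}{a_0}+\sum_{p=1}^mb_p\geq0 .
$$
So $j\sim_tl$, and $W_\pm$ have the same label.

Finally suppose that $q\in N_i$. The directions in which the Hessian of $f$ at $q$ is positive form a nonempty open set which is symmetric about the origin. Since $N_i$ has smooth boundary, one of these directions points strictly into $N_i$. Hence $N_i$ meets $O\cap U$, and the common label is the class of $i$.
\end{proof}

\begin{lemma}\label{lem:global}
If $c_{ij}(y_0)\geq t$, then $i\sim_tj$.
\end{lemma}

\begin{proof}
Take a sequence of paths from $N_i$ to $N_j$ on which the minimum of $f$ tends to $c_{ij}(y_0)$. Follow each path from its last point in $N_i$ until it first meets another collar, then from its last point in that collar, and so on until $N_j$ is reached. This gives distinct indices $i=i_0,\dots,i_r=j$, and subpaths in $K$ which join consecutive collars. After passing to a subsequence, the indices do not depend on the path, and the subpaths converge in Hausdorff distance. So it suffices to show that $i\sim_tj$ whenever a connected set $C\subset K\cap\{f\geq t\}$ meets both $N_i$ and $N_j$.

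Assign to each $q\in C$ the label given by Lemma~\ref{lem:local}. Since $C\subset\overline U$, this assignment is well defined and locally constant. Hence it is constant. Its value is the class of $i$ on $C\cap N_i$, and the class of $j$ on $C\cap N_j$.
\end{proof}

\section{The Spanning Tree Inequality}\label{sec:tree}

We keep the partition $B_1,\dots,B_k$ of the last section, and let $h_i(y)\coloneqq\max_{B_i}f_y$ be the support function of $X(B_i)$.

\begin{proposition}\label{prop:tree}
There is a Lipschitz function $u$ on $\R^{n+1}$, positively homogeneous of degree one, such that
\begin{enumerate}
\item[(i)] $u\leq\sum_ih_i-\max_ih_i$;
\item[(ii)] $\cL u\geq0$ on $Y$ in the sense of distributions;
\item[(iii)] if $k=2$, then $\nabla u\in X(\Sigma)$ almost everywhere.
\end{enumerate}
\end{proposition}

\begin{proof}
We first fix the collars $N_i$, and shrink them at the end. Set
$$
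v(y)\coloneqq\max_T\sum_{ij\in T}c_{ij}(y),
$$
where $T$ ranges over the spanning trees of the complete graph on $\{1,\dots,k\}$. Then $v$ is homogeneous, and Lipschitz with constant $(k-1)\max|X|$.

\emph{Part 1: the upper bound.}
Let $\hat h_i(y)\coloneqq\max_{N_i}f_y$, so that $c_{ij}\leq\min\{\hat h_i,\hat h_j\}$. Choose any vertex of $T$ as its root, and assign to each edge its endpoint farther from the root. Every other vertex is then used exactly once. Hence
\begin{equation}\label{eq:v-upper}
v\leq\sum_i\hat h_i-\max_i\hat h_i .
\end{equation}

\emph{Part 2: the differential inequality.}
Fix a nonexceptional $y_0\in Y$, and give the edge $ij$ the weight $c_{ij}(y_0)$. Call the edge \emph{good} if it has a barrier at the level equal to its weight. We apply Kruskal's algorithm \cite{kruskal}: examine the edges in order of decreasing weight, and accept each one unless it closes a cycle. This produces a spanning tree $T$ of maximal weight, however ties are broken. We break them in favor of good edges.

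An edge of weight $t$ which is not good is then examined after all the edges which generate $\sim_t$. By Lemma~\ref{lem:global}, its endpoints are already connected at that stage, so it is rejected. Thus every edge of $T$ is good. Adding the barriers of these edges, we obtain a smooth function $\beta$ near $y_0$ with
\begin{equation}\label{eq:support}
\beta\leq v,\qquad\beta(y_0)=v(y_0),\qquad\cL\beta(y_0)\geq0 .
\end{equation}

If a smooth function $\psi$ touches $v$ from above at $y_0$, then it also touches $\beta$ from above, so $\cL\psi(y_0)\geq0$. In other words, $\cL v\geq0$ in the viscosity sense away from the exceptional points. Since $\cL$ is linear and elliptic with smooth coefficients, the same holds in the sense of distributions \cite{ishii}; here the term $mv$ may be regarded as a continuous right-hand side.

To remove the exceptional points, multiply a nonnegative test function by cutoffs which vanish within distance $\varepsilon$ of them, and integrate by parts once. Since $v$ is Lipschitz, the error is $O(\varepsilon^{n-1})$. So $\cL v\geq0$ on all of $Y$.

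When $k=2$, the function $\beta$ in \eqref{eq:support} is a single barrier. If $v$ is differentiable at $y_0$, then $\nabla v(y_0)=\nabla\beta(y_0)\in X(\Sigma)$. By homogeneity, $\nabla v\in X(\Sigma)$ almost everywhere.

\emph{Part 3: shrinking the collars.}
Let $v_\mu$ correspond to a sequence of collars which shrink to $B_1,\dots,B_k$. A subsequence converges locally uniformly to a homogeneous Lipschitz function $u$. Since $X$ is continuous, \eqref{eq:v-upper} gives (i), and Part~2 gives (ii).

The nonnegative measures $\cL v_\mu$ converge to $\cL u$, so their masses are locally bounded. Pair $\cL(v_\mu-u)$ with $\zeta(v_\mu-u)$, where $\zeta\geq0$ is a cutoff on $Y$. By ellipticity and the uniform Lipschitz bound,
$$
\int_Y\zeta\,|\nabla_Y(v_\mu-u)|^2\leq C\sup_{\operatorname{supp}\zeta}|v_\mu-u|\longrightarrow0 .
$$
By homogeneity, a subsequence of $\nabla v_\mu$ converges to $\nabla u$ almost everywhere in $\R^{n+1}$. Since $X(\Sigma)$ is closed, (iii) follows.
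\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:width}}\label{sec:proofs}

\subsection{Grouping the contours}\label{sec:grouping}
Assume the hypotheses of Theorem~\ref{thm:width}. We show that, for every conjugate pair $s_\pm$,
\begin{equation}\label{eq:linear}
d\leq\frac{R_-}{s_-}+\frac{R_+}{s_+}+V .
\end{equation}
By Lemma~\ref{lem:conjugate}, this proves Theorem~\ref{thm:width}.

Let $\Gamma_+$ and $\Gamma_-$ be the unions of the upper and lower contours, and write $V=V_++V_-$ accordingly. If $R(\Gamma_+)\leq R_+$, we place all the upper boundary components in a single set $B_i$, and put $z_i\coloneqq d$. If $R(\Gamma_+)>R_+$, then there are at least two upper components. In that case we let each of them be a separate set $B_i$, and let $z_i$ be the minimum of $z$ on $X(B_i)$. We treat the lower components in the same way, with $z_i\coloneqq0$ in the first case, and $z_i$ equal to the maximum of $z$ on $X(B_i)$ in the second.

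Let $I_\pm$ be the sets of upper and lower indices, $u$ be given by Proposition~\ref{prop:tree}, and
$$
\varphi(s)\coloneqq\bar u(s)-s\Big(\sum_iz_i-d\Big).
$$
Since $\ell s=0$, \eqref{eq:average} gives $\ell\varphi\geq0$.

Suppose that $s>0$. By Proposition~\ref{prop:tree}(i),
$$
u\leq\sum_{I_-}h_i+g,\qquad g\coloneqq\sum_{I_+}h_i-\max_{I_+}h_i .
$$
For either grouping of the lower contours,
$$
\sum_{I_-}\bar h_i(s)\leq R_-+s\sum_{I_-}z_i .
$$
If the upper contours form one group, then $g=0$ and $\sum_{I_+}z_i=d$. Otherwise, since $\max_{I_+}h_i$ is the support function of $\Gamma_+\subset\{z\geq d\}$,
$$
\bar g(s)\leq R_++s\Big(\sum_{I_+}z_i+V_+\Big)-R(\Gamma_+)-sd
<s\Big(\sum_{I_+}z_i-d\Big)+sV_+ .
$$
Thus in both cases
\begin{equation}\label{eq:upper}
\varphi(s)\leq R_-+sV_+\qquad(s>0).
\end{equation}

For $s<0$ we exchange the roles of the two sides. We have $\sum_{I_+}\bar h_i(s)\leq R_++s\sum_{I_+}z_i$, while the average of $\sum_{I_-}h_i-\max_{I_-}h_i$ is at most $s\sum_{I_-}z_i+|s|V_-$. Hence
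\begin{equation}\label{eq:lower}
\varphi(s)\leq R_++sd+|s|V_-\qquad(s<0).
\end{equation}
Now Lemma~\ref{lem:ODE} yields
\begin{equation}\label{eq:chain}
0\leq\frac{\varphi(s_-)}{s_-}+\frac{\varphi(-s_+)}{s_+}
\leq\frac{R_-}{s_-}+\frac{R_+}{s_+}+V-d,
\end{equation}
which is \eqref{eq:linear}. Note that the second inequality is strict unless the contours on each side form a single group.

\subsection{The length inequality}
Now assume the hypotheses of Theorem~\ref{thm:main}. For a closed curve $\gamma$ in $\R^2$, the width in a direction $\theta$ is at most half the total variation of $\langle\gamma,\theta\rangle$. Averaging over $\theta$ shows that the mean radius of $\gamma$ is at most its length divided by $2\pi$. So we may take $R_\pm=L_\pm/2\pi$, and $V=0$. Then \eqref{eq:width} becomes \eqref{eq:main}, and \eqref{eq:linear} with $s_\pm=\sinh\alpha$ becomes \eqref{eq:total}.

\subsection{Rigidity}
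Suppose that equality holds in \eqref{eq:main}. Take $s_\pm$ from Lemma~\ref{lem:conjugate}, and let $\lambda\coloneqq R_\pm/w(s_\pm)$. Then $d=\lambda(Z(s_-)+Z(s_+))$, and equality holds throughout \eqref{eq:chain}. In particular $k=2$ and $\varphi=\bar u$.

By Lemma~\ref{lem:ODE} and \eqref{eq:average}, the nonnegative measure $\cL u$ vanishes on the band $-s_+<s<s_-$. So $u$ is smooth there. Let $h_\pm(\theta)$ be the support functions of the horizontal projections of $\Gamma_\pm$. By Proposition~\ref{prop:tree}(i), the functions
$$
G_-\coloneqq h_-(\theta)-u,\qquad G_+\coloneqq h_+(\theta)+sd-u
$$
are nonnegative on $Y$. Equality in \eqref{eq:upper} at $s_-$ shows that $R(\Gamma_-)=R_-$ and $\bar G_-(s_-)=0$.

Since $\ell\varphi\geq0$ and $\varphi$ is Lipschitz, $\bar G_-''=-\varphi''$ is locally bounded above. A nonnegative function with this property vanishes to second order at each of its zeros. Hence $\bar G_-(s)=O((s-s_-)^2)$. As $G_-\geq0$, the same bound holds for each of its Fourier coefficients in $\theta$. Likewise, the Fourier coefficients of $G_+$ are $O((s+s_+)^2)$.

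For the constant mode we obtain $\varphi(s_-)=R_-$ and $\varphi'(s_-)=0$. Together with $\ell\varphi=0$, this gives
$$
\varphi(s)=\lambda w(s)+\lambda s\big(Z(s_-)-Z(s)\big)\qquad(-s_+\leq s\leq s_-).
$$
Next let $a(s)$ be a real Fourier coefficient of $u$ of frequency $j\geq1$. On the band it satisfies
$$
\Big(\frac{a'}{w}\Big)'=(j^2-1)\frac{a}{w^3},\qquad a'(s_-)=a'(-s_+)=0 .
$$
Multiplying by $a$ and integrating, we find that $a$ is constant, and that $a=0$ if $j\geq2$. Therefore $u=\langle x_0,\theta\rangle+\varphi(s)$ on the band, for some $x_0\in\R^2$. By homogeneity,
$$
\nabla u(\theta,s)=\Big(x_0+\lambda w(s)\theta,\ \lambda\big(Z(s_-)-Z(s)\big)\Big).
$$

By \eqref{eq:profile}, these points fill the portion $0<z<d$ of a catenoid $\mathcal C$ which meets the two planes in circles of radii $R_\pm$. By Proposition~\ref{prop:tree}(iii) and continuity, $X(\Sigma)$ contains this portion. Now $\mathcal C$ is the zero set of a real analytic function $P$ on $\R^3$, and $P\circ X$ vanishes on a set of positive area in the interior of $\Sigma$. Since $\Sigma$ is connected, $P\circ X\equiv0$. Finally, $0\leq z\leq d$ on $\Sigma$ by the maximum principle. So $X(\Sigma)=\mathcal C\cap\{0\leq z\leq d\}$, which completes the proof of Theorem~\ref{thm:main}.

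\begin{note}
We have not shown that the term $V$ in \eqref{eq:width} can be omitted when several nonhorizontal contours lie on one side of the slab. Our argument also does not give the sharp criterion in higher codimension, or in terms of the $(n-1)$-dimensional measure of the contours when $n\geq3$.
\end{note}

\end{document}
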